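# Gauge algebra actions on the BPS cohomology of Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** String theory predicts that the BPS states of a Calabi–Yau threefold with a curve of ADE singularities form a representation of a simple Lie algebra. This paper constructs that representation for projective threefolds with singularities of uniform type. Hecke correspondences along the rulings of the exceptional surfaces make the Lie algebra act on the vanishing cycle cohomology of the moduli spaces of one-dimensional stable sheaves. The construction covers all finite type Dynkin diagrams, as well as Kac–Moody configurations. It yields Weyl invariance and a hard Lefschetz theorem for the complexes underlying Gopakumar–Vafa invariants, away from cycles containing the singular curve.

## Introduction

Let $X$ be a projective Calabi–Yau threefold resolving a curve of ADE singularities. Its exceptional surfaces $D_i$ are ruled, with fibre classes $\alpha_i$, and the numbers $-D_i\cdot\alpha_j$ form the Cartan matrix of a simple Lie algebra $\mathfrak g$. According to Katz, Morrison and Plesser [KMP], string theory on $X$ acquires the gauge algebra $\mathfrak g$ when the fibres shrink, so its BPS states should fill out representations of $\mathfrak g$. Szendrői [Sz1] proved that the Artin group of $\mathfrak g$ acts on the derived category of $X$, and in [Sz2] he calls this a "holomorphic shadow" of the gauge symmetry. The aim of this paper is to construct the action of the Lie algebra itself.

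Following Maulik and Toda [MT], the space of BPS states of charge $\beta\in H_2(X,\mathbb Z)$ is $H^*(M_\beta,\varphi)$. Here $M_\beta$ is the moduli space of stable sheaves of class $\beta$ and Euler characteristic one, and $\varphi$ is its sheaf of vanishing cycles, suitably oriented. The main result, Theorem 4.3, says that

$$\bigoplus_{\beta\in\Lambda}H^*(M_\beta,\varphi)$$

is a representation of $\mathfrak g$ for every nontrivial coset $\Lambda$ of the root lattice. The generators $e_i,f_i$ add and remove a fibre of $D_i$, and $h_i$ acts by $-D_i\cdot\beta$. Nothing is assumed about the singularities of $M_\beta$ or the supports of the sheaves. Curves lying inside the exceptional surfaces are allowed, and they can give infinite-dimensional modules.

For surfaces, actions of this kind are due to Nakajima [Na] and Yoshioka [Yo]; the use of one-dimensional sheaves with $\chi=1$ comes from [Yo]. In dimension three, the actions known to me concern quivers with potential, where the moduli space is a global critical locus; see [COZZ] and its references. On a compact threefold, Kinjo–Park–Safronov [KPS] and Descombes [De] constructed Hall products, associative up to sign, and these supply the raising operators below. A numerical form of the Weyl symmetry, for stable pair invariants and a single ruled surface, was proved by Buelles and Moreira [BM].

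The main work lies in the relations. The lowering operator is expressed as a residue, and its commutator with the raising operator is read off from a comparison of two hyperbolic localizations. This strategy is modelled on the $R$-matrices of [MO] and the coproducts of [Da, JKL]. The comparison cannot be checked locally on the base of the ruling, so I construct a critical chart along the whole base curve. The Serre relations follow from a dimension count.

The geometric setting contains the projective Calabi–Yau case of [Sz1]. As there, rulings with singular fibres and $A_{2n}$ singularities with monodromy are not treated. When the base curves have positive genus, the orientation may need a twist by a local system of finite order (Proposition 2.2). This twist does not change the numerical invariants.

**Structure of the paper.** Section 1 describes the configurations of surfaces and the modifications of stable sheaves along them. Section 2 recalls hyperbolic localization, fixes the orientations and constructs the chart. The operators are defined in Section 3. Section 4 contains the relations, the main results and examples.

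**Conventions.** $X$ is a smooth complex projective threefold with trivial canonical bundle and $H^1(\mathcal O_X)=0$. Constructible sheaves have complex coefficients, and functors between them are derived. I write $T=\mathbb C^*$, and $z\in H^2(BT)$ is the first Chern class of the character of weight one.

## 1. Ruled surfaces and stable sheaves

### 1.1. Configurations

A *ruled configuration* is a finite set of smooth surfaces $D_i\subset X$, with $\mathbb P^1$-bundle structures $p_i\colon D_i\to B_i$ over smooth connected curves, satisfying two conditions.

* **(R1)** No fibre of $p_i$ lies in $D_j$ for $j\ne i$, and any two distinct fibres in the configuration meet in a scheme of length at most one.
* **(R2)** The fibre classes $\alpha_i$ are linearly independent in $H_2(X,\mathbb Q)$, and $\bigoplus_i H_3(D_i,\mathbb Q)\to H_3(X,\mathbb Q)$ is injective.

By adjunction and (R1), $a_{ij}=-D_i\cdot\alpha_j$ is a generalized Cartan matrix. Let $\mathfrak g$ be the Lie algebra generated by $e_i,f_i,h_i$ with the relations

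$$[h_i,h_j]=0,\quad [h_i,e_j]=a_{ij}e_j,\quad [h_i,f_j]=-a_{ij}f_j,\quad [e_i,f_j]=\delta_{ij}h_i,$$

$$(\operatorname{ad}e_i)^{1-a_{ij}}e_j=(\operatorname{ad}f_i)^{1-a_{ij}}f_j=0\qquad(i\ne j).$$

Let $Q\subset H_2(X,\mathbb Z)$ be the lattice spanned by the $\alpha_i$.

The *Dynkin case* is that of a crepant resolution $g\colon X\to\bar X$, where $\bar X$ is projective with singularities of uniform ADE type along a smooth curve $B$. Type $A_{2n}$ with nontrivial monodromy is excluded.

**Lemma 1.1.** *In the Dynkin case the exceptional surfaces form a ruled configuration, and $\mathfrak g$ is the simple Lie algebra of the ADE diagram folded by the monodromy.*

*Proof.* Condition (R1) and the Cartan matrix are read off from the description of the surfaces in [Sz1, Sections 2.4 and 4.3]. The matrix is nondegenerate, so the $\alpha_i$ are independent.

Let $\mathcal R$ be the local system on $B$ formed by the second rational homology of the fibres of $g$. Then $\bigoplus H_3(D_i,\mathbb Q)=H_1(B,\mathcal R)$. The intersection form of $X$ pulls back to the pairing given by Poincaré duality on $B$ and the negative definite form on $\mathcal R$. This pairing is nondegenerate, which gives (R2). ∎

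### 1.2. Sheaves on the rulings

Define $\Phi_i\colon D^b(B_i)\to D^b(X)$ by $\Phi_i(\tau)=p_i^*\tau\otimes\mathcal O_{D_i}(-1)$, where $\mathcal O_{D_i}(-1)$ has degree $-1$ on the fibres. For $t\in B_i$, put $S^i_t=\Phi_i(\mathbb C_t)$. I call these *fibre sheaves*. They are simple objects in the abelian category of one-dimensional sheaves with $R\Gamma=0$. Let $\mathfrak A_\gamma$ be the stack of objects of class $\gamma$ in this category.

Let $\mathfrak S^i_m$ be the stack of sheaves of length $m$ on $B_i$. It is smooth and irreducible of dimension zero. Write $\mathfrak S^i=\mathfrak S^i_1=B_i\times BT$.

**Lemma 1.2.**

(i) *On sheaves of finite length, $\Phi_i$ is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$. It embeds $\mathfrak S^i_m$ as an open substack of $\mathfrak A_{m\alpha_i}$.*

(ii) *Suppose that $\operatorname{Hom}(E,S^i_t)=0$ for all $t$. There is a coherent sheaf $V_E$ on $B_i$ with*
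$$\operatorname{Ext}^1(E,\Phi_i\tau)=\operatorname{Hom}(V_E,\tau)$$
*for $\tau$ of finite length. An extension has no quotient $S^i_t$ exactly when the corresponding map $V_E\to\tau$ is surjective.*

(iii) *If $E=S^j_s$ with $j\neq i$, then $V_E$ is cyclic of length $-a_{ij}$.*

*Proof.* For $A,A'$ in the image of the sheaves of finite length, there is an exact sequence
$$0\to\operatorname{Ext}^1_{D_i}(A,A')\to\operatorname{Ext}^1_X(A,A')\to\operatorname{Hom}(A,A'\otimes\omega_{D_i}).$$
The last term vanishes because $\omega_{D_i}$ has degree $-2$ on fibres. Since $p_i^*$ is fully faithful and $\mathfrak S^i_m$ is smooth, (i) follows.

In (ii), the left adjoint of $\Phi_i$ takes $E$ to a complex in degrees $\le-1$. Let $V_E$ be its cohomology in degree $-1$. Maps from the extension to $S^i_t$ form the kernel of $\operatorname{Hom}(\tau,\mathbb C_t)\to\operatorname{Hom}(V_E,\mathbb C_t)$, which proves (ii).

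In (iii), let $F$ be the support of $E$. Then $V_E\cong p_{i*}\mathcal O_{F\cap D_i}$, which is cyclic by (R1). ∎

### 1.3. Hecke modifications

Fix a coset $\Lambda\neq Q$ of $Q$ in $H_2(X,\mathbb Z)$. From now on $\beta\in\Lambda$; in particular $\beta\neq0$.

Let $\mathfrak M_\beta$ be the stack of one-dimensional sheaves $E$ of class $\beta$ with $\chi(E)=1$, equipped with a trivialization of $\det R\Gamma(E)$. The trivialization removes scalar automorphisms and is unaffected by extension by acyclic sheaves. Such an $E$ is stable, for any polarization, exactly when every nonzero quotient has $\chi\ge1$. The stable locus $M_\beta\subset\mathfrak M_\beta$ is the usual projective moduli scheme.

Let $\mathfrak Z^j_\beta\subset\mathfrak M_\beta$ consist of the stable sheaves together with the middle terms of exact sequences
$$0\to E\to E'\to S^j_t\to0,\qquad E\text{ stable}.\tag{1}$$

**Lemma 1.3.** *Let $S$ be a fibre sheaf.*

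(i) *A nonzero map from $S$ to a stable sheaf is injective with stable cokernel. A nonsplit extension $0\to S\to E'\to E\to0$ with $E$ stable has $E'$ stable.*

(ii) *The substack $\mathfrak Z^j_\beta$ is open. The stack of sequences (1) maps homeomorphically onto $\mathfrak Z^j_\beta\setminus M_\beta$.*

(iii) *If $E'\in\mathfrak Z^j_{\beta+\alpha_i}$ and $S^i_t\subset E'$, then $E'/S^i_t\in\mathfrak Z^j_\beta$. The space of such subsheaves is proper over $\mathfrak Z^j_{\beta+\alpha_i}$.*

*Proof.* Every proper quotient of $S$ has finite length, so a nonzero map from $S$ to a pure sheaf is injective. If the target is stable, so is the cokernel, by the criterion above. In the extension in (i), a subsheaf of $E'$ with $\chi\ge1$ must surject onto $E$ and meet $S$ in $0$ or $S$. It is therefore a splitting or all of $E'$.

In (1), the only nonzero quotient of $E'$ with $\chi\le0$ is $S^j_t$, because the image of $E$ in such a quotient must vanish. A destabilizing quotient of a generization of $E'$ specializes to this one. By Lemma 1.2(i) it is a fibre sheaf, and its kernel is stable. With properness of Quot schemes, this gives (ii).

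In (iii), if $E'$ is stable, apply (i). If $E'$ is as in (1), the subsheaf either splits (1) or lies in $E$, where (i) applies again. Subsheaves are points of the spaces $\mathbb P\operatorname{Hom}(S^i_t,E')$, which gives properness. ∎

## 2. Vanishing cycles

### 2.1. Hyperbolic localization

The stacks above are d-critical. An orientation, meaning a square root of $\det R\operatorname{Hom}(E,E)$, determines a perverse sheaf $\varphi$ on each [Jo, BBBJ].

A *chart* of a d-critical stack $\mathfrak X$ is a smooth morphism $[R/H]\to\mathfrak X$, with $H$ a torus, together with a presentation of the d-critical scheme $R$ as $\operatorname{Crit}(W)$. Here $W$ is an invariant function on a smooth affine $H$-variety $U$. On $R$, the sheaf $\varphi$ is a shift of the vanishing cycle sheaf $\varphi_W\mathbb C_U$, tensored with a local system of rank one.

Given a point $x$ and a torus $H\subset\operatorname{Aut}(x)$, there is a *minimal* chart at $x$, by [AHR, Theorem 1.2] and [Jo, Proposition 2.7]. It has a fixed point over $x$ at which the tangent space of $U$ is $T_x\mathfrak X$ and the relative tangent space is $\operatorname{Lie}\operatorname{Aut}(x)/\operatorname{Lie}H$.

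A cocharacter of $H$ has a fixed locus $U^0$ and an attracting locus $U^+$. Hyperbolic localization is $!$-restriction to $U^+$ followed by $*$-restriction to $U^0$. It commutes with $\varphi_W$, and the Thom isomorphism identifies its value on $\mathbb C_U$ with a shift of $\mathbb C_{U^0}$. I call the resulting isomorphism of vanishing cycle sheaves *standard*.

The global version uses the stacks of graded and filtered objects,
$$\operatorname{Grad}\mathfrak X\xleftarrow{\ \mathrm{gr}\ }\operatorname{Filt}\mathfrak X\xrightarrow{\ \mathrm{ev}\ }\mathfrak X.$$
A component of $\operatorname{Grad}\mathfrak X$ has *index zero* if the positive and negative weight parts of $T_x\mathfrak X-\operatorname{Lie}\operatorname{Aut}(x)$ have equal virtual dimension. This always holds below, since the Euler form vanishes on one-dimensional sheaves.

**Theorem 2.1** ([De], [KPS]). *Let $\mathfrak X$ be an oriented d-critical stack, quasi-separated with affine stabilizers. Then $\operatorname{Grad}\mathfrak X$ inherits a d-critical structure and an orientation. On its components of index zero there is an isomorphism*
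$$\varphi_{\operatorname{Grad}\mathfrak X}\cong\mathrm{gr}_*\mathrm{ev}^!\varphi_{\mathfrak X}.$$
*It is compatible with smooth pullback, and in every chart it is standard up to sign. Braden's isomorphism, also compatible with smooth pullback, identifies $\mathrm{gr}_*\mathrm{ev}^!\varphi$ with $\mathrm{gr}_!\mathrm{ev}^*\varphi$ for the opposite grading.*

Call an isomorphism *admissible* if in every chart it is a locally constant multiple of the standard one. On a connected stack it is unique up to a constant. Composites of admissible isomorphisms are admissible, by transitivity of Thom isomorphisms. In a chart, Braden's isomorphism takes the standard isomorphism to its Verdier dual counterpart for $\mathrm{gr}_!\mathrm{ev}^*$.

Wherever $\mathrm{ev}$ is proper, an admissible isomorphism followed by the counit $\mathrm{ev}_*\mathrm{ev}^!\varphi\to\varphi$ gives a map on cohomology, the *Hall product*.

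### 2.2. Orientations

Joyce and Upmeier [JU] constructed orientations on all stacks of coherent sheaves on $X$ which are compatible with direct sums, up to isomorphism. With these orientations, $\varphi_{\operatorname{Grad}}$ is isomorphic to the exterior product of the sheaves $\varphi$ of the graded pieces.

A family of one-dimensional sheaves over a base $Y$ has a cycle class in $H^4(Y\times X,\mathbb Z)$, and hence a map $H_1(Y,\mathbb Z)\to H_3(X,\mathbb Z)$. Thus a character $\kappa$ of $H_3(X,\mathbb Z)$ defines local systems of rank one on our stacks. They are pulled back from the Chow variety of $X$ and are multiplicative in exact sequences.

**Proposition 2.2.** *There is a character $\kappa$ of finite order such that, after tensoring the Joyce–Upmeier sheaves with its local systems, $\varphi|_{\mathfrak S^i}\cong\mathbb C$ for every $i$.*

*Proof.* The stack $\mathfrak S^i$ is smooth of dimension zero, so the untwisted sheaf on it is a local system of order at most two. This is a character of $H_1(B_i,\mathbb Z)=H_3(D_i,\mathbb Z)$. By (R2), the direct sum of these groups embeds in $H_3(X,\mathbb Z)$. The characters therefore have a common extension $\kappa$ of finite order. ∎

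From now on $\varphi$ denotes the twisted sheaf. By multiplicativity, admissible isomorphisms $\varphi\boxtimes\varphi\cong\mathrm{gr}_*\mathrm{ev}^!\varphi$ still exist. If all $B_i$ are rational, take $\kappa=1$. If the map in (R2) is injective modulo two, $\kappa$ can be taken with values $\pm1$, and the twist is just a change of orientation.

### 2.3. A chart along a subvariety

**Lemma 2.3.** *Let $R$ be an affine $T$-scheme with an invariant d-critical structure, and let $\Gamma\subset R^T$ be a smooth closed subvariety. Suppose that $\Omega_R|_\Gamma$ has projective dimension at most one and that its part of weight zero is locally free. Then some affine equivariant étale neighbourhood of $\Gamma$ is, as a d-critical scheme, the critical locus of an invariant function on a smooth affine $T$-variety.*

*Proof.* Embed $R$ in a representation $U$, with ideal $I$. The d-critical structure is the class modulo $I^2$ of an invariant function $W$ with $dW\in I\Omega_U$. Two changes are allowed. One may add invariant elements of $I^2$ to $W$. One may also replace $U$ by an equivariant vector bundle over it, with $R$ in the zero section. Bundles on $\Gamma$ extend to an étale neighbourhood of $\Gamma$ in $U^T$, so after base change any graded bundle on $\Gamma$ may be used.

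Near $x\in\Gamma$, take homogeneous analytic coordinates $(u,y)$ with $R\subset\{y=0\}$ and with as few coordinates $u$ as possible. Put $W_0=W(u,0)$. By [Jo, Proposition 2.7], $I=(\partial W_0,y)$; also $W\equiv W_0\bmod I^2$. The kernel of the Hessian of $W$ at $x$ contains $T_xR$. If the two are equal, the derivatives of $W$ generate $I$ at $x$, by Nakayama's lemma. So it suffices to arrange this equality at every point of $\Gamma$.

Let $N^w$ be the part of $T_U|_\Gamma$ of weight $w$, and let $L^w\subset(N^w)^\vee$ be the image of $I$. By hypothesis each $L^w$ is locally free, and $L^0$ is a subbundle. In weight zero the Hessian lies in $\operatorname{Sym}^2L^0$, so it can be cancelled by an element of $I^2$. Adjoining variables in $L^0$ and adding their pairing with $N^0$ then gives the required kernel.

Now fix $w>0$ and abbreviate $\pm w$ to $\pm$. The Hessian gives a map $h\colon N^-\to L^+$. Let $\iota\colon N^-\to(L^-)^\vee$ be the natural map. The local coordinates $(u,y)$ give splittings $N^\pm=N_0^\pm\oplus N_1^\pm$. With $h_0$ the Hessian of $W_0$,
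$$L^+=h_0(N_0^-)\oplus(N_1^+)^\vee,\qquad L^-=h_0^t(N_0^+)\oplus(N_1^-)^\vee,\qquad h=h_0+b\iota$$
for some map $b$. The image of $h_0$ is locally free, say of rank $k$. It follows that
$$(h,\iota)\colon N^-\to L^+\oplus(L^-)^\vee$$
has constant rank $k+\operatorname{rk}N_1^-$. Let $V$ be its image, and choose a projection $\ell$ onto $V$ over the affine variety $\Gamma$.

Adjoin variables $p\in L^+$ of weight $-w$ and $q\in V^\vee$ of weight $w$. Adding an element of the square of the new ideal of $R$ changes the Hessian to
$$\big((v^+,q),(v^-,p)\big)\longmapsto\langle hv^--p,\,v^+\rangle+\langle q,\,\ell(p,\iota v^-)\rangle .$$
At the centre $x$ of the coordinates, the map $L^+_x\to(N^+_x)^\vee$ has a kernel of dimension $k$. A vector $(v^-,p)$ is null exactly when $\xi=hv^--p$ lies in that kernel and $(hv^-,\iota v^-)=\ell(\xi,0)$. The null space of weight $-w$ therefore has dimension
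$$k+\operatorname{rk}N^--\operatorname{rk}V=\operatorname{rk}N_0^-.$$
The two spaces being paired differ in dimension by $\operatorname{rk}N_0^+-\operatorname{rk}N_0^-$, so the null space of weight $w$ has dimension $\operatorname{rk}N_0^+$. These are the dimensions of the corresponding parts of $T_xR$, as required. ∎

## 3. Raising and lowering operators

### 3.1. Comparing the two directions

Fix a node $i$ and a connected component $c$ of $\mathfrak M_\beta$. Let $\mathfrak E^+$ be the stack of extensions with subsheaf $S\in\mathfrak S^i$ and quotient $E\in c$. Let $\mathfrak E^-$ be the stack of extensions in the other order. Each has maps
$$c\times\mathfrak S^i\xleftarrow{\ \mathrm{gr}\ }\mathfrak E^\pm\xrightarrow{\ \mathrm{ev}\ }\mathfrak M_{\beta+\alpha_i}$$
and a section $\sigma$ of $\mathrm{gr}$, given by split sequences. In both cases $u=\mathrm{ev}\circ\sigma$ is the direct sum map. The contraction lemma gives $\mathrm{gr}_*=\sigma^*$. Choose admissible isomorphisms
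$$\zeta^\pm\colon\varphi\boxtimes\mathbb C\xrightarrow{\ \sim\ }\sigma^*\mathrm{ev}^!\varphi .$$

The torus $T$ scales $S$, and so acts on the fibre of $\mathrm{ev}$ over $E\oplus S$. At a fixed point, the fibre sheaf is either $S$ itself or a subsheaf (respectively quotient) of $E$. Hence the split sequence is open and closed in the fixed locus.

Work over a scheme of finite type mapping to $c\times B_i$, and invert $z$. By the localization theorem, $\sigma^*\mathrm{ev}^!\varphi$ is a direct summand of $u^*\mathrm{ev}_!\mathrm{ev}^!\varphi$. The counit therefore gives morphisms
$$\lambda^\pm\colon\varphi\boxtimes\mathbb C\to u^*\varphi,$$
compatible with base change.

Consider a $T$-chart $R\subset U$ of $\mathfrak M_{\beta+\alpha_i}$, and a component $R^0$ of its fixed locus lying over $c\times\mathfrak S^i$. Along $R^0$, let $N^\pm$ be the positive and negative weight parts of $T_U$. Let $\Theta^\pm$ be those of the relative tangent bundle of the chart.

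**Lemma 3.1.** *The morphisms $\lambda^\pm$ are invertible. Put $r=(\lambda^-)^{-1}\lambda^+$. If $\zeta^\pm$ is $a^\pm$ times the standard isomorphism, then on $R^0$*
$$r=\frac{a^+}{a^-}\cdot\frac{\operatorname{eu}(N^--\Theta^-)}{\operatorname{eu}(N^+-\Theta^+)}=\pm\frac{a^+}{a^-}\Big(1+c_1\big(R\operatorname{Hom}(S,E)\big)z^{-1}+O(z^{-2})\Big),\tag{2}$$
*where $\operatorname{eu}$ is the equivariant Euler class.*

*Proof.* The attracting or repelling locus $R^\pm$ embeds in $\mathfrak E^\pm\times_{\mathfrak M}R$. Both spaces are smooth over $\mathfrak E^\pm$, and the normal bundle along $R^0$ is $\Theta^\mp$. Hence $\lambda^\pm$ is $\operatorname{eu}(\Theta^\mp)^{-1}$ times the natural map from the hyperbolic localization of $\varphi$ on $R$ to $\varphi|_{R^0}$. That map becomes invertible when $z$ is inverted. Its composite with the restriction $(\varphi_W\mathbb C_U)|_{U^0}\to\varphi_W\mathbb C_{U^0}$ is multiplication by $\operatorname{eu}(N^\mp)$, since this is true before applying $\varphi_W$. This proves the first equality.

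The tangent complex at $E\oplus S$ has only the weights $0,\pm1$. So for $w\ge2$ the parts of $N-\Theta$ of weights $\pm w$ are dual under the Hessian, and contribute a sign. The parts of weights $\pm1$ have equal rank. The ratio of Euler classes is therefore $\pm(1-c_1(N-\Theta)z^{-1}+\cdots)$, where $N=N^+\oplus N^-$ and $\Theta=\Theta^+\oplus\Theta^-$.

On a chart, $\omega_U^2$ restricts to $\det R\operatorname{Hom}(E',E')$ times the square of the relative canonical bundle, where $E'$ is the universal sheaf [Jo, BBBJ]. Apply this to $U$ and to $U^0$, and use Serre duality. The result is $c_1(N-\Theta)=-c_1(R\operatorname{Hom}(S,E))$. ∎

In particular the constant term of $r$ is a nonzero scalar. **Given $\zeta^+$, I always scale $\zeta^-$ so that this scalar is $1$.** On $M_\beta\times B_i$, write $r=1+r_1z^{-1}+\cdots$. Pulling back to $M_\beta\times B_i$, applying $r_1$ and integrating over $B_i$ gives an endomorphism $\int_{B_i}r_1$ of $\varphi$ on $M_\beta$.

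**Proposition 3.2.** $\displaystyle\int_{B_i}r_1=D_i\cdot\beta$.

*Proof.* An identity between endomorphisms of a perverse sheaf can be checked near a point $E\in M_\beta$. However, $r_1$ has degree two and is not determined locally on $B_i$. So a single chart is needed along all of $\{E\}\times B_i$.

For $n\gg m\gg0$, let $G$ parametrize sheaves $E'\in\mathfrak Z^i_{\beta+\alpha_i}$ with a surjection $\mathbb C^n\oplus\mathbb C^n\to H^0(E'(m))$. This is a quasiprojective scheme, smooth over $\mathfrak Z^i_{\beta+\alpha_i}$. The torus $T$ acts on it through the second summand. Direct sums of surjections onto the sections of a stable sheaf and of a fibre sheaf form components of the fixed locus. Let $G^0$ be the one lying over $E$. It is a bundle with simply connected fibres over a component of $M_\beta\times B_i$.

Embed $G$ equivariantly in a projective space, linearized with weight zero on $G^0$. The points of $G^0$ are then closed semistable orbits. So $G^0$ has an invariant open neighbourhood in $G$ with a quasiprojective good quotient. By Jouanolou's device, this quotient carries an affine space bundle with affine total space. Pulling it back gives an affine $T$-scheme $R$, smooth over $\mathfrak M=\mathfrak M_{\beta+\alpha_i}$. It has a fixed component $R^0$ which is an affine space bundle over $G^0$.

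Let $\Gamma$ be the fibre of $R^0$ over $E$. It is smooth over $B_i$. The cotangent triangle gives an exact sequence
$$0\to\mathcal H^0(\mathbb L_{\mathfrak M}|_\Gamma)\to\Omega_R|_\Gamma\to\Omega_{R/\mathfrak M}|_\Gamma\to\mathcal H^1(\mathbb L_{\mathfrak M}|_\Gamma)\to0 .$$
The outer terms are locally flat pullbacks from the curve $B_i$, and the third term is locally free. Hence $\Omega_R|_\Gamma$ has projective dimension at most one. Its part of weight zero is locally free, since $R^0$ is smooth over $M_\beta$. By Lemma 2.3, formula (2) holds on an étale neighbourhood of $\Gamma$ in $R^0$.

Let $M'$ be a contractible analytic neighbourhood of $E$. Since the fibres are simply connected, $R^0$ has a continuous section over $M'\times B_i$. As $B_i$ is compact, this section lifts to the étale neighbourhood after shrinking $M'$. Pulling (2) back along it gives $r_1=c_1(R\operatorname{Hom}(S,E))$ on $M'\times B_i$. By Grothendieck–Riemann–Roch, this class has degree $D_i\cdot\beta$ on $B_i$. ∎

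### 3.2. Fixing the constants

The compatibilities of [JU] are given only up to isomorphism. The next lemma supplies the associativity needed here.

**Lemma 3.3.** *The isomorphisms $\zeta^+$ can be chosen, for all nodes and components, so that the following hold for all $i,j$.*

(a) *On filtrations with successive quotients $S^i_t,E,S^j_s$, the two composites of $\zeta^+$ and $\zeta^-$ agree.*

(b) *On extensions with subsheaf $S^i_t\oplus S^j_s$, where the two fibres are disjoint, the composites of the $\zeta^+$ in the two orders agree. The same holds for $\zeta^-$ and quotients $S^i_t\oplus S^j_s$.*

*Proof.* Start with any choice. Each assertion compares two admissible isomorphisms over a connected stack, so their ratio is a constant. Let $\omega(c,i,j)$ be the ratio in the first assertion of (b).

Take a minimal $T^2$-chart at $E\oplus S^i_t\oplus S^j_s$, with the fibres disjoint. Its weights are $0,\pm z_1,\pm z_2$. Attracting loci thus depend only on the signs of $z_1$ and $z_2$, and the standard isomorphisms commute in all three comparisons. The sign in (2) for adding one fibre sheaf does not depend on whether the other has been added. Hence all three ratios equal $\omega(c,i,j)$, and it suffices to make this constant $1$.

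First, $\omega(c,i,i)=1$ automatically. Up to a constant, the composite of the two $\zeta^+$ is an admissible isomorphism for $c\times\mathfrak S^i_2$ combined with one for the flags in $\mathfrak S^i_2$. On the smooth stack $\mathfrak S^i_2$ the sheaf $\varphi$ is a local system. The second isomorphism amounts to a trivialization of its pullback to $\mathfrak S^i\times\mathfrak S^i$. Exchanging the factors multiplies this trivialization by $\omega(c,i,i)$. At a point of the diagonal the exchange acts through the connected group $\operatorname{Aut}(S\oplus S)=\mathrm{GL}_2$, hence trivially.

Next, partially order the components of $\coprod_{\beta\in\Lambda}\mathfrak M_\beta$ by addition of fibre sheaves. By (R2), a pair $c\le c'$ determines how many sheaves of each kind are added. Attach to the pair the $\mathbb C^*$-torsor of admissible isomorphisms for extension by a direct sum of such sheaves with disjoint supports. By the previous paragraph this does not depend on an ordering of the summands. Composition makes these torsors a central extension of the ordered set, viewed as a category.

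Additions commute, so each connected part of the ordered set is directed and has contractible nerve. The central extension therefore splits, and a splitting gives the required $\zeta^+$. ∎

### 3.3. The operators

Let $g\colon X\to\bar X$ be any morphism to a projective variety which contracts the fibres of the rulings; $\bar X$ may be a point. Let $C$ be the Chow variety of one-cycles on $\bar X$ of class $g_*\beta$, which is independent of $\beta\in\Lambda$. Every stack considered maps to $C$ by $E\mapsto g_*[E]$, compatibly with $\mathrm{gr}$ and $\mathrm{ev}$. Denote all these maps by $\pi$, and put
$$\mathcal G_\beta=\pi_*(\varphi|_{M_\beta})\in D^b_c(C).$$

Restrict $\mathfrak E^\pm$ to stable $E$. By Lemma 1.3, the nonsplit locus $P\subset\mathfrak E^+$ is the projective scheme of pairs $S\subset E'$ with $E'\in M_{\beta+\alpha_i}$. This is the Hecke correspondence. Define
$$e_i\colon\ \mathcal G_\beta\to\pi_*(\varphi\boxtimes\mathbb C)\overset{\zeta^+}{\cong}\pi_*\mathrm{ev}^!\varphi\to\pi_*(\mathrm{ev}^!\varphi|_P)\to\mathcal G_{\beta+\alpha_i},$$
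$$f_i\colon\ \mathcal G_{\beta+\alpha_i}\to\pi_!(\mathrm{ev}^*\varphi|_P)\to\pi_!\mathrm{ev}^*\varphi\cong\pi_!(\varphi\boxtimes\mathbb C)\to\mathcal G_\beta .$$
Both lines use $\mathfrak E^+$. In the second, the isomorphism is obtained from $\zeta^-$ by Braden's theorem, and the last map is the trace $H^0_c(\mathfrak S^i)\to\mathbb C$. The sign of the trace is fixed by the next lemma.

To test identities between such morphisms, fix any $K\in D^b_c(C)$ and write $H(\mathfrak Y)=\operatorname{Hom}^*(\pi^*K,\varphi|_{\mathfrak Y})$. By Yoneda's lemma it suffices to prove the identities on the groups $H(M_\beta)$. The closed stratum (1) gives a Hall product
$$m^-\colon H(M_\beta\times\mathfrak S^j)=H(M_\beta\times B_j)[z]\longrightarrow H(\mathfrak Z^j_{\beta+\alpha_j}),$$
and $u^*m^-=\lambda^-$. Put
$$\Delta=(\lambda^-)^{-1}u^*\colon H(\mathfrak Z^j_{\beta+\alpha_j})\to H(M_\beta\times B_j)[z^{\pm1}].$$

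**Lemma 3.4.** *Every $v\in H(M_{\beta+\alpha_j})$ has a lift $\tilde v\in H(\mathfrak Z^j_{\beta+\alpha_j})$, and*
$$f_jv=\int_{B_j}\operatorname{Res}_z\Delta\tilde v,$$
*where $\operatorname{Res}_z$ takes the coefficient of $z^{-1}$.*

*Proof.* Since $\Delta m^-$ is the inclusion, $m^-$ is injective. Its source is the cohomology with supports in the closed stratum, so the long exact sequence gives the lift.

The formula is a sheaf version of Kalkman's residue formula [Ka]. Since $\operatorname{Hom}(E,S)=0$, the stack $\mathfrak E^+$ is a cone over $M_\beta\times\mathfrak S^j$, and $P$ is the complement of its zero section. With $F=\mathrm{ev}^*\varphi$, there is a triangle
$$(\mathrm{gr}|_P)_!F\to\mathrm{gr}_!F\to u^*\varphi\to\tag{3}$$
whose second map corresponds to $\lambda^-$ under Braden's isomorphism.

Let $\epsilon$ be the projection along $BT$. Apply to (3) the functorial triangle $\epsilon_*\to\epsilon_*[z^{-1}]\to\epsilon_!\to$. The first term of (3) is $z$-torsion, because $P$ is a scheme. So the boundary of $u^*\tilde v$ is a class on $P$, namely the pullback of $v$.

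Chasing the resulting $3\times3$ diagram shows that the image of this class in $\epsilon_!\mathrm{gr}_!F$ is, up to a universal sign, the class of $\Delta\tilde v$ in
$$H(M_\beta\times B_j)\otimes\mathbb C[z^{\pm1}]/\mathbb C[z].$$
The trace takes the coefficient of $z^{-1}$ and integrates over $B_j$. I absorb the universal sign into it. ∎

## 4. The Lie algebra action

### 4.1. The commutator

**Proposition 4.1.** *On $\mathcal G_\beta$ one has $[e_i,f_j]=-\delta_{ij}\,D_i\cdot\beta$.*

*Proof.* Take $v\in H(M_\beta)$ and a lift $\tilde v\in H(\mathfrak Z^j_\beta)$. By Lemma 1.3(iii), the Hall product with $1\in H^0(\mathfrak S^i)$ defines a class $m^+\tilde v\in H(\mathfrak Z^j_{\beta+\alpha_i})$. This class lifts $e_iv$.

Restrict it to the direct sums $E\oplus S^j_t$ with $E$ stable. By proper base change, the restriction is a pushforward from the space of subsheaves $S^i_s\subset E\oplus S^j_t$. After inverting $z$, it is the sum of the contributions of two parts of the fixed locus.

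On the first part the subsheaf is $S^j_t$ itself. This requires $i=j$, and the contribution is $\lambda^+(v\boxtimes1)$ by definition.

On the second part the subsheaf lies in $E$. The quotient is $(E/S^i_s)\oplus S^j_t$, with $E/S^i_s$ stable and $T$ scaling the second summand. The contribution is therefore $\Psi(u^*\tilde v)$, for a $\mathbb C[z^{\pm1}]$-linear map $\Psi$ independent of $\tilde v$.

To determine $\Psi$, take $\tilde v=m^-y$, so that $v=0$. By Lemma 3.3(a), $m^+m^-y=m^-(e_i\otimes1)y$. Hence $\Psi\lambda^-=\lambda^-(e_i\otimes1)$. For general $\tilde v$ this gives
$$\Delta(m^+\tilde v)=\delta_{ij}\,r(v\boxtimes1)+(e_i\otimes1)\Delta\tilde v .$$
Take the residue and integrate over $B_j$. By Lemma 3.4 and Proposition 3.2,
$$f_je_iv=\delta_{ij}(D_i\cdot\beta)\,v+e_if_jv.\qquad∎$$

### 4.2. The Serre relations

**Proposition 4.2.** *For $i\neq j$ and $n=1-a_{ij}$, one has $(\operatorname{ad}e_i)^ne_j=(\operatorname{ad}f_i)^nf_j=0$.*

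*Proof.* Put $\gamma=n\alpha_i+\alpha_j$. Let $\mathfrak N\subset\mathfrak A_\gamma$ be the closed substack of sheaves whose composition factors are $n$ sheaves $S^i_t$ and one sheaf $S^j_s$. Recording the factors maps $\mathfrak N$ to $Y=\operatorname{Sym}^nB_i\times B_j$. Let $\mathcal F$ be the pushforward to $Y$ of the $!$-restriction of $\varphi$ to $\mathfrak N$.

Fix a component $c$ of $\mathfrak M_\beta$ and an admissible isomorphism for extensions of sheaves in $c$ by sheaves in $\mathfrak A_\gamma$. By transitivity, $e_i^{n-k}e_je_i^k$ acts on classes from $c$ as the Hall product with a class $x_k\in H^0(Y,\mathcal F)$. This class is the pushforward of $1$ from the corresponding stack of flags in $\mathfrak N$, for a suitably scaled admissible isomorphism. It suffices to prove that
$$x=\sum_k(-1)^k\binom nk x_k$$
vanishes.

Let $Y^\circ\subset Y$ be the open set where some $S^i_t$ has support disjoint from those of all the other factors. Near a point of $Y^\circ$ this factor splits off as a direct summand. Each flag stack is then a disjoint union of pieces, indexed by the position of this summand in the word $e_i^{n-k}e_je_i^k$.

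If deleting that position leaves the same word, two pieces are canonically isomorphic. Their admissible isomorphisms agree generically by Lemma 3.3(b), and hence everywhere. So locally $x$ depends linearly on the image of $(\operatorname{ad}e_i)^ne_j$ under the derivation $e_i\mapsto1$, $e_j\mapsto0$ of the free algebra. That image is zero. Thus $x$ vanishes locally on $Y^\circ$.

Every $A\in\mathfrak N$ sits in a unique sequence
$$0\to A_0\to A\to\Phi_i\tau\to0$$
in which $A_0$ has no quotient $S^i_t$. The sheaf $A_0$ must have a quotient $S^j_s$, with kernel $\Phi_i\tau_0$. By Lemma 1.2, $\tau_0$ is a quotient of a cyclic sheaf of length $n-1$ determined by $s$. This has two consequences. The length $m$ of $\tau$ is at least one. Moreover, there are finitely many $A_0$ for each $s$, each with scalar automorphisms, so for fixed $m$ they form a stack $\mathfrak P$ of dimension at most zero.

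The number $m$ is upper semicontinuous and stratifies $\mathfrak N$. By uniqueness and properness of Quot schemes, a stratum is homeomorphic to the stack of all extensions over $\mathfrak P\times\mathfrak S^i_m$. By Theorem 2.1 and base change, its contribution to $\mathcal F$ is the pushforward of the $!$-restriction of a perverse sheaf to $\mathfrak P\times\mathfrak S^i_m$.

This stack has dimension at most $0$. Since $m\ge1$, the preimage of $Y\setminus Y^\circ$ is nowhere dense in each $\{A_0\}\times\mathfrak S^i_m$, so it has dimension at most $-1$. The $!$-restriction of a perverse sheaf to a substack of dimension at most $d$ lies in degrees $\ge-d$. Therefore $\mathcal F$ lies in degrees $\ge0$, and its $!$-restriction to $Y\setminus Y^\circ$ lies in degrees $\ge1$. So $x$ is a section of $\mathcal H^0(\mathcal F)$ supported on $Y\setminus Y^\circ$, and every such section is zero.

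The Verdier duals of the $f_i$ are the raising operators for the dual sheaves, which are the twists by $\kappa^{-1}$. They are defined by admissible isomorphisms, which satisfy Lemma 3.3(b) because the $\zeta^-$ do. No other normalization was used above, so the same proof applies to them. ∎

### 4.3. The main results

**Theorem 4.3.** *Let $X$ be a projective Calabi–Yau threefold with a ruled configuration, and let $\mathfrak g$ be its Lie algebra. Let $\Lambda\neq Q$ be a coset of the root lattice, and orient the moduli spaces as in Proposition 2.2. Then the operators $e_i$, $f_i$ and $h_i|_{\mathcal G_\beta}=-D_i\cdot\beta$ define an action of $\mathfrak g$ on the complex $\bigoplus_{\beta\in\Lambda}\mathcal G_\beta$. In particular, $\mathfrak g$ acts on*
$$\bigoplus_{\beta\in\Lambda}H^k(M_\beta,\varphi)$$
*for every $k$.*

*Proof.* The relations involving brackets with $h_i$ follow from the grading. The others are Propositions 4.1 and 4.2. ∎

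Now consider the Dynkin case, with $g\colon X\to\bar X$ the contraction. Let $C^\circ\subset C$ be the open set of cycles which do not contain $B$, and put $\mathcal G^\circ_\beta=\mathcal G_\beta|_{C^\circ}$.

Recall the Maulik–Toda formula for the Gopakumar–Vafa numbers:
$$\sum_k\chi\big({}^p\mathcal H^k(\mathrm{hc}_*\varphi)\big)\,y^k=\sum_{h\ge0}n_{h,\beta}\,(y^{1/2}+y^{-1/2})^{2h},$$
where $\mathrm{hc}$ maps $M_\beta$ to the Chow variety of $X$. Here it is evaluated for the Joyce–Upmeier orientation. The twist by $\kappa$ is pulled back along $\mathrm{hc}$ and has no effect. The paper [MT] imposes a further condition on the orientation, which I do not verify. The numbers $n_{0,\beta}$ are independent of the orientation.

**Theorem 4.4.** *In the Dynkin case the following hold.*

(i) *Only finitely many $\mathcal G^\circ_\beta$ with $\beta\in\Lambda$ are nonzero. The action on their sum integrates to the simply connected group with Lie algebra $\mathfrak g$.*

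(ii) *The operators $\exp(e_i)\exp(-f_i)\exp(e_i)$ define an action of the Artin group, and give isomorphisms $\mathcal G^\circ_\beta\cong\mathcal G^\circ_{\beta+(D_i\cdot\beta)\alpha_i}$.*

(iii) *If $d=D_i\cdot\beta>0$, then $e_i^d\colon\mathcal G^\circ_\beta\to\mathcal G^\circ_{\beta+d\alpha_i}$ is an isomorphism. In particular, $\mathcal G^\circ_\beta$ is a direct summand of $\mathcal G^\circ_{\beta+\alpha_i}$.*

(iv) *If $C^\circ=C$, then in every genus $h$ the numbers $n_{h,\beta}$, $\beta\in\Lambda$, are the weight multiplicities of a finite-dimensional virtual representation of $\mathfrak g$.*

*Proof.* For $E\in M_\beta$ over $C^\circ$, the support of $E$ meets only finitely many fibres of $p_i$. So the sheaf $V_E$ of Lemma 1.2 has finite length, and this length is bounded since $M_\beta$ is of finite type. The operator $e_i^k$ is supported on stable extensions of such $E$ by sheaves $\Phi_i\tau$ with $\tau$ of length $k$. By Lemma 1.2(ii) there are none for large $k$. Thus $e_i$ is locally nilpotent. So is $f_i$, which lowers the degree with respect to an ample divisor.

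By the representation theory of $\mathfrak{sl}_2$, the set of $\beta$ with $\mathcal G^\circ_\beta\neq0$ is invariant under the Weyl group. It lies in the half-space where an ample divisor is positive. The Weyl translates of this half-space have bounded intersection in the real affine span of $\Lambda$, so the set is finite. Statements (i)–(iii) now follow from the corresponding facts about finite-dimensional representations.

A stable sheaf has connected support. Over a point of $C^\circ$, its contracted components therefore lie in the finitely many fibres of $g$ which meet its other components. So $\mathrm{hc}(M_\beta)\to C$ is finite over $C^\circ$. If $C^\circ=C$, the Maulik–Toda formula can thus be evaluated with ${}^p\mathcal H^k(\mathcal G_\beta)$. For each $k$, the algebra $\mathfrak g$ acts on the cohomology of $\bigoplus_\beta{}^p\mathcal H^k(\mathcal G_\beta)$, which gives (iv). ∎

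### 4.4. Projective examples

Theorems 4.3 and 4.4 apply to the threefolds with uniform $A_n$ singularities in weighted projective spaces studied in [KMP], and to the example of type $C_2$ in [Sz2]. The condition $C^\circ=C$ holds whenever $g_*\beta$ has smaller degree than $B$.

The restriction to $C^\circ$ in Theorem 4.4 is necessary. Let $X$ contain $D=\mathbb P^1\times\mathbb P^1$, with independent ruling classes $\alpha$ and $\delta$, and take the configuration consisting of $D$ ruled by $\alpha$. For $k\ge0$, the structure sheaves of the curves of class $\delta+k\alpha$ on $D$ form a component $\mathbb P^{2k+1}$ of $M_{\delta+k\alpha}$. The Hecke correspondences preserve this collection of components, and $h$ acts on the $k$-th by $2k+2$. In each odd cohomological degree $d$, the weights $|d|+1,|d|+3,\dots$ occur once each. These components therefore carry a direct sum of irreducible lowest weight Verma modules for $\mathfrak{sl}_2$.
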